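\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\sfs}{{\mathsf s}}
\newcommand{\sff}{{\mathsf f}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
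\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[vortex strings in the Ginzburg-Landau wave equation]
{Vortex strings in the Ginzburg-Landau wave equation: optimal rate, profile and law of motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a timelike minimal surface of codimension two in $\R^{1+N}$, $N\ge3$, with compact orientable time slices, we construct solutions of the Ginzburg-Landau wave equation whose zero sets are smooth and converge smoothly to that surface. The energy-momentum tensors converge at the optimal rate $|\ln\e|^{-1}$. Up to errors of order $\e|\ln\e|$, each solution is the planar vortex times a phase solving the linear wave equation, and its zero set obeys the renormalized equation of motion of a global cosmic string.
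\end{abstract}
\maketitle

\section{introduction}

In this paper we construct solutions $u:\R^{1+N}\to\C$ of
\begin{equation}\label{gl}
\Box u+\frac1{\e^2}(|u|^2-1)u=0,\qquad \Box=\p_t^2-\Delta,\qquad 0<\e\ll1,
\end{equation}
on a time slab, with a vortex that follows a given timelike minimal surface $\Gamma$ of codimension $2$. We determine how fast the vortex converges to $\Gamma$, what the solution looks like pointwise, and which equation the vortex satisfies before the limit is taken. Throughout, $L:=|\ln\e|$.

\subsection{mathematical background}

The energy-momentum tensor of $u$ is
\[
\cT^\alpha_{\e,\beta}(u)=\delta^\alpha_\beta\Big(\frac12\ip{\p^\gamma u}{\p_\gamma u}+\frac{(|u|^2-1)^2}{4\e^2}\Big)-\ip{\p^\alpha u}{\p_\beta u},
\]
where $\ip ab=\re(a\bar b)$ and indices are raised with the Minkowski metric $\operatorname{diag}(-1,1,\dots,1)$. The energy density is $e_\e(u)=\cT^0_{\e,0}(u)$. The tensor $\cT(\Gamma)$ is the Minkowski orthogonal projection onto $T\Gamma$, times the Minkowski area measure of $\Gamma$. Let $\tilde d=\min\{1,\dist(\cdot,\Gamma)\}$, and let $W^{-1,1}$ be the dual norm to that of compactly supported Lipschitz functions.

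Jerrard \cite[Theorem 2]{J} proved that if the slices of $\Gamma$ are tori, then there are solutions for which
\begin{equation}\label{old}
\Big\|\frac1{\pi L}\cT_\e(u)-\cT(\Gamma)\Big\|_{W^{-1,1}}\le CL^{-1/2},\qquad \int\tilde d^{\,2}e_\e(u)\le C
\end{equation}
on compact time intervals. His theorem covers a class of potentials subject to a growth condition, which for \eqref{gl} means $N\le4$. It gives no pointwise description of the solution or of its zero set. As far as we know, \eqref{old} has not been improved. A related result for the abelian Higgs model is in \cite{CJ}.

Much more is known for real-valued $u$. The scalar theorem of \cite{J} was extended in \cite{GJ,EJ}, and del Pino, Jerrard and Musso \cite{dPJM} obtained pointwise asymptotics in every dimension by linearizing about approximate solutions of arbitrarily high order. For complex $u$, the closest work concerns a different equation. Del Pino, Juneman, Musso and Wei \cite{dPJMW} constructed solutions of the Gross-Pitaevskii equation in $\R^3$ with a vortex filament within $C/L$ of a given binormal flow. They derive a nonlocal correction to that flow, solve the corrected equation by Nash-Moser iteration, and then build approximations of arbitrary order.

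In physics, a vortex of \eqref{gl} is called a global string. Formal arguments predict that it has tension close to $\pi L$ and is driven by the regular part of its own phase field, which is dual to the Kalb-Ramond field \cite{LR,DQ,BS}.

\subsection{new results}

Write $z=re^{i\vt}\in\R^2$ and $z^\perp=iz$. The planar vortex is $U_1(z)=q(r)e^{i\vt}$, where
\[
q''+\frac{q'}r-\frac q{r^2}+(1-q^2)q=0,\qquad q(0)=0,\quad q(\infty)=1,\quad q'>0.
\]
It is smooth, and $|\p_r^l(1-q)|\le C_l(1+r)^{-2-l}$; see \cite{HH}. Set
\[
\kappa:=\int_0^\infty\big(rq'^2-(q^2)'\ln r\big)\,dr-\frac12.
\]

Let $S$ be a timelike surface of codimension $2$ with an orthonormal normal frame $\nu_1,\nu_2$ and mean curvature vector $H$. Near $S$ we use the Fermi coordinates $(y,z)\mapsto y+z^j\nu_j(y)$, $y\in S$. A \emph{vortex phase} for $S$ is a smooth function $\Theta$ on the complement of $S$, with values in $\R/2\pi\mathbb Z$, such that $\Box\Theta=0$ and, near $S$,
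\begin{equation}\label{phase}
\Theta=\vt+c(y)+\big(\tfrac12H(y)\ln r+\bb(y)\big)\cdot z^\perp+O(r^2\ln^2r).
\end{equation}
We call the normal field $\bb$ the \emph{regular part} of $\Theta$.

Below, constants depend on $\Gamma$, $T_0$ and the choices made in the construction, but not on $\e$. An estimate involving $m$ derivatives is asserted for $\e$ below a threshold that may depend on $m$.

\begin{theorem}\label{T1}
Let $N\ge3$. Let $\Gamma\subset(-T,T)\times\R^N$ be a smooth embedded timelike minimal surface, swept out by a closed orientable manifold $\Sigma$ of dimension $N-2$. Let $0<T_0<T$ and $\Omega=(-T_0,T_0)\times\R^N$. For all small $\e$ there is a smooth solution $u_\e$ of \eqref{gl} in $\bar\Omega$, equal to $1$ for $x$ outside a fixed ball, such that
\begin{equation}\label{c1}
\frac cL\le\Big\|\frac1{\pi L}\cT_\e(u_\e)-\cT(\Gamma)\Big\|_{W^{-1,1}(\Omega)}\le\frac CL,\qquad \int_\Omega\tilde d\,e_\e(u_\e)\le C.
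\end{equation}
The zero set of $u_\e$ is the part in $\bar\Omega$ of a smooth timelike surface $\Gamma_\e$. This surface is the graph over $\Gamma$ of a normal field $h_\e$, and
\begin{equation}\label{c2}
\|h_\e\|_{C^m}\le C_m/L\qquad\text{for every }m.
\end{equation}
There is a vortex phase $\Theta_\e$ for $\Gamma_\e$ such that
\begin{equation}\label{c3}
\sup_\Omega\big|u_\e-q(d_\e/\e)\,e^{i\Theta_\e}\big|\le C\e L.
\end{equation}
Here $d_\e$ is the Fermi distance $r$ from $\Gamma_\e$ in a tube of fixed radius $r_0$, and $d_\e=r_0$ elsewhere.
\end{theorem}

Let $\cJ$ be the Jacobi operator of $\Gamma$, that is, the linearization of the mean curvature of normal graphs.

\begin{theorem}\label{T2}
In Theorem \ref{T1}, the mean curvature $H_\e$ of $\Gamma_\e$ and the regular part $\bb_\e$ of $\Theta_\e$ satisfy
\begin{equation}\label{law}
\big\|(L+\kappa)H_\e-2\bb_\e\big\|_{C^m}\le C_m\,\e L\qquad\text{for every }m.
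\end{equation}
Away from $\Gamma$, $\Theta_\e$ converges smoothly to a vortex phase $\Theta$ for $\Gamma$, with regular part $\bb$. There are smooth normal fields $h_j$, independent of $\e$, such that for all $l$ and $m$,
\begin{equation}\label{series}
\Big\|h_\e-\sum_{j=1}^lL^{-j}h_j\Big\|_{C^m}\le C_{l,m}L^{-l-1},\qquad \cJ h_1=2\bb.
\end{equation}
If $\phi$ is any smooth real solution of $\Box\phi=0$ with compactly supported data, the solutions can also be chosen so that the limiting phase is $\Theta+\phi$.
\end{theorem}

\begin{remark}\label{R:opt}
No other choice of solutions with a vortex along $\Gamma$ gives a better rate than \eqref{c1}. Take $r_0$ small, and consider the normal circles of radius $r\in(r_0,2r_0)$ about points of $\Gamma$ with $|t|<T_0/2$. Suppose that on each of them a smooth map $u$ either vanishes somewhere or has nonzero degree. If $|u|\ge\frac12$ on a circle, the degree forces the energy on it to be at least $c$. Otherwise $|u|$ stays below $\frac34$ or varies by $\frac14$, and the same bound holds. Testing $\cT^0_{\e,0}$ with a fixed cutoff that vanishes near $\Gamma$ gives the lower bound in \eqref{c1}.

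The rate in \eqref{c2} is also attained, since a suitable $\phi$ makes $\bb\not\equiv0$ and hence $h_1\not\equiv0$.
\end{remark}

\begin{remark}
Orientability is necessary, because a transversal zero set of a complex function is orientable. The manifold $\Sigma$ need not be connected, and no condition is placed on the initial velocity of $\Gamma$.
\end{remark}

\begin{remark}
We treat only the cubic nonlinearity. The solutions come from special data, which depend on $T_0$. We do not claim that the errors $\e L$ in \eqref{c3} and \eqref{law} are optimal.
\end{remark}

\subsection{about the proofs}

The vortex is displaced from $\Gamma$ by about $1/L$, which is far more than its width $\e$. One therefore cannot linearize about a vortex centered on $\Gamma$. Instead of constructing a better center first, we estimate the exact solution directly.

We work in coordinates adapted to $\Gamma$, as in \cite{J}, and pull back the \emph{action} by an unknown diffeomorphism that straightens the vortex. The unknowns are then a displacement, a phase and an amplitude. In a suitable norm, all derivatives of the action of order at least two are bounded independently of $\e$, and the second derivative yields a coercive energy. The equation can then be differentiated along $\Gamma$ any number of times, like a quasilinear wave equation. This gives \eqref{c1} and \eqref{c2}. Once $\Gamma_\e$ is known to be smooth, we apply the same estimate again with $\Gamma_\e$ in place of $\Gamma$. This gives \eqref{c3} and \eqref{law}.

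Some ingredients are borrowed. Modulation and the separation of phase from amplitude are standard for vortices; see for example \cite{GPS}. The quantity $\tilde\vp$ below is a version of Alinhac's good unknown \cite{Al}. We also use the nondegeneracy theorem of del Pino, Felmer and Kowalczyk \cite{dPFK}.

\section{notation and assumptions}

\subsection{general notation}\label{S:not}

We work on $[t_0,t_1]\times\R^N$, in coordinates in which the reference surface is $[t_0,t_1]\times\Sigma$ with $\Sigma\subset\R^N$ fixed. A tube around $\Sigma$ is identified with $\Sigma\times B_{6r_0}$, where $r_0<1/10$. Its points are $(y,z)$, with $y=(t,y')$, and we set $r=6r_0$ outside it. Indices $a,b$ refer to $y$, indices $j,l$ to $z$, and Greek indices to all variables. From now on $\nabla$ and $\Delta$ act in $z$ only, and $d$ is the space-time differential. Integrals and divergences refer to a fixed volume form that is a product in the tube and standard outside a ball.

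We fix a smooth map $e^{i\theta_0}:\R^N\setminus\Sigma\to S^1$, equal to $e^{i\vt}$ in the tube and to $1$ outside a ball. Its existence is part of Lemma \ref{L:model}. Let $\chi_0,\chi,\lambda$ be smooth radial cutoffs with values in $[0,1]$, such that:
\begin{itemize}
\item $\chi_0=1$ on $B_{3r_0}$, and $\chi_0$ is supported in $B_{4r_0}$;
\item $\chi=1$ on $B_{\rho/2}$, and $\chi$ is supported in $B_\rho$, where $\rho<r_0$ is fixed in Lemma \ref{L:coer};
\item $\lambda=1$ near $0$, and $\lambda$ is supported in $B_1$.
\end{itemize}
Put $\lambda_\e=\lambda(\cdot/\e)$ and
\[
w=1-\chi_0\,(1-q(r/\e)),\qquad U=we^{i\theta_0},\qquad \omega=(1-\lambda_\e)\nabla\vt.
\]

Let $\cZ$ be a finite family of vector fields consisting of $\p_t$, the fields $\chi_0Y$ for $Y$ in a spanning family of vector fields on $\Sigma$, and spatial fields supported in $\{r>r_0\}$ that span the tangent space where $r\ge2r_0$. We take the last ones to be constant outside a ball. For $r\le r_0$, every $Z\in\cZ$ has the form $Z^a(y)\p_a$. We write $Z^I$ for a product of $|I|$ such fields, acting on tensors and densities by Lie differentiation. \emph{In this section and in the Appendix, $O(\cdot)$ bounds are understood to persist after applying any $Z^I$.}

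\subsection{change of variables}

For a Lorentzian metric $g$ and a function $\mu>0$, put $G=\mu g^{-1}$ and
\[
\cN(u)=-\p_\alpha(G^{\alpha\beta}\p_\beta u)+\mu\e^{-2}(|u|^2-1)u.
\]
If $g$ is the Minkowski metric and $\mu$ is its volume density, then $\cN(u)=0$ is \eqref{gl}. To prepare the data we modify the equation in the past, and so we consider
\begin{equation}\label{model}
\cN(u)=Vu,\qquad u=U\ \text{ for $t$ near }t_0.
\end{equation}
We call $(g,\mu,V)$, with $V$ complex-valued, a \emph{model} if the following hold uniformly in $\e$.
\begin{itemize}
\item[(M1)] $g^{-1},\mu,V$ are bounded in every $C^m$. The quantities $\mu$ and $-g^{00}$ and the spatial block of $g^{-1}$ are uniformly positive. Outside a fixed ball, $g$ is the Minkowski metric, $\mu=1$ and $V=0$.
\item[(M2)] For $r<4r_0$ we have $g^{jl}=\delta^{jl}+O(r^2)$, $g^{aj}=O(r)$, and
\[
\mu=\mu_0(y)\big(1-H(y)\cdot z+O(r^2)\big),\qquad H=O(1/L).
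\]
\item[(M3)] For $t$ near $t_0$ we have $H=0$, $\cN(U)=VU$, and $\im V=-\p_\alpha(G^{\alpha\beta}\p_\beta\theta_0)$ on $\{r>0\}$.
\end{itemize}
The expansions in (M2) hold in Fermi coordinates about any timelike surface. If $\mu$ is the volume density of $g$, then $H$ is the mean curvature of that surface.

\begin{lemma}\label{L:model}
Let $T_0<T_1<T_2<T$. There are coordinates as above and a model on $[-T_2,T_2]$ with the following properties. The coefficients $g,\mu,\im V$ do not depend on $\e$, we have $H=0$, and $(y,z)$ are Fermi coordinates for $g$ in the tube. For $t\ge-T_1$, the equation is \eqref{gl} and $\{z=0\}$ is $\Gamma$. Finally, $\bar\Omega\subset\{|t|<T_1\}$.
\end{lemma}

\begin{proof}
{\bf Step 1.} A closed oriented submanifold of $S^N$ of codimension $2$ is the transversal zero set of a section of a complex line bundle. This bundle is trivial when $N\ge3$. Hence the slice of $\Gamma$ at time $0$ is the transversal zero set of a smooth map $\Psi:\R^N\to\C$ equal to $1$ outside a ball. Choose an orthonormal normal frame on $\Gamma$ in the homotopy class determined by $d\Psi$. Then $\Psi/|\Psi|$ is homotopic to $e^{i\vt}$ in the punctured tube, and it can be deformed to the required map $e^{i\theta_0}$.

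{\bf Step 2.} Parametrize $\Gamma$ by $y=(y^0,y')$, with $y^0=t$ and $\p_{y^0}$ orthogonal to the slices. Use Fermi coordinates near $\Gamma$. There $dy^0$ and $\p_{y^0}$ are timelike, and $y^0-t=O(r)$.

Given $\delta>0$, take a cutoff $\chi_1(r)$ equal to $1$ near $0$, supported in $\{r<\delta\}$, with $r|\chi_1'|\le\delta$. For $\tau=t+\chi_1(y^0-t)$ we have
\[
d\tau=(1-\chi_1)\,dt+\chi_1\,dy^0+O(\delta),
\]
which is timelike for small $\delta$. The field $(1-\chi_1)\p_t+\chi_1\p_{y^0}$ is timelike too. Normalize it so that its derivative of $\tau$ is $1$, and transport coordinates from $\{\tau=0\}$ along its flow. Rename $\tau$ as $t$, and take $r_0$ so small that $\chi_1=1$ in the tube.

{\bf Step 3.} Let $(g_+,\mu_+)$ be the Minkowski metric and its density in these coordinates. Let $g_-$ be $-dt^2$ plus a fixed Riemannian metric, which is a product in the tube and Euclidean outside a ball. Let $\cN_-$ be the operator associated with $(g_-,1)$. Then $\cN_-(U)=0$ for $r<3r_0$, and $\cN_-(U)/U$ is bounded in every $C^m$. Since $\nabla w\cdot\nabla\vt=0$, its imaginary part is $-\p_\alpha(g_-^{\alpha\beta}\p_\beta\theta_0)$.

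Take $\sigma(t)\in[0,1]$ equal to $1$ near $-T_2$ and to $0$ for $t\ge-T_1$, and set
\[
g^{-1}=(1-\sigma)g_+^{-1}+\sigma g_-^{-1},\qquad \mu=(1-\sigma)\mu_++\sigma,
\]
\begin{equation}\label{V}
V=\sigma\,\cN_-(U)/U-i\,\p_\alpha\big(G^{\alpha\beta}\p_\beta((1-\sigma)\phi)\big).
\end{equation}
Here $\phi$ is a free wave as in Theorem \ref{T2}, possibly zero. Convex combinations preserve the positivity in (M1) and the identity $g^{-1}dr=\p_r$, which characterizes Fermi coordinates. Finally, $H=0$ because $\Gamma$ is minimal.
\end{proof}

\subsection{the approximate solution}

Fix a model, and let $\ell=1+L^{-1}|\ln r|$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{L:phase}
There is a real function $\vp_*=O(1)$, smooth for $r>0$ and vanishing near $t_0$ and outside a fixed ball, such that
\[
-\p_\alpha\big(G^{\alpha\beta}\p_\beta(\theta_0+\vp_*)\big)=\im V\qquad\text{for }r>0.
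\]
For $r<3r_0$ it satisfies $r^l\nabla^{l+1}\vp_*=O(\ell)$ for all $l\ge0$. There is a field $\bb(y)=O(1)$ such that, for $r<r_0$,
\begin{equation}\label{exp}
\begin{gathered}
\Delta\vp_*=H\cdot\nabla\vt+O(\ell),\\
\nabla\big(\vp_*-(\tfrac12H\ln r+\bb)\cdot z^\perp\big)=O(r|\ln r|\,\ell).
\end{gathered}
\end{equation}
\end{lemma}

We smooth $\vp_*$ in the core by setting
\[
\vp_0=\vp_*+\lambda_\e\big(\vp_*(y,0)-\vp_*\big),\qquad \Theta_0=\theta_0+\vp_0,\qquad u_0=we^{i\Theta_0}.
\]
Then $(r+\e)^l\nabla^{l+1}\vp_0=O(1)$ for $r<3r_0$. Define
\[
p^0=e^{-i\Theta_0}du_0=dw+iw\,d\Theta_0,\qquad \cE=e^{-i\Theta_0}\big(\cN(u_0)-Vu_0\big).
\]
We write $p^0_z$ for the normal components of $p^0$. The force on the vortex is
\[
K(y)=\int\chi\,\ip{\cE}{p^0_z}\,dz .
\]

\begin{lemma}\label{L:res}
The residual $\cE$ vanishes near $t_0$ and outside a fixed ball, and
\begin{equation}\label{res}
\re\cE=O\big((r+\e)^{-1}\big),\qquad \im\cE=O\big(\e^2(r+\e)^{-3}\big).
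\end{equation}
Moreover,
\begin{equation}\label{force}
K=\pi\mu_0\big((L+\kappa)H-2\bb\big)+O(\e L).
\end{equation}
In particular, $K=O(1)$.
\end{lemma}

\section{variational stability estimates}

In this section we work in $\R^2$ with $\e=1$, and $U=U_1$. For real $\eta$, let $\bar\eta=\int\lambda\eta/\int\lambda$. We say that $(\eta,\psi)$, with $\psi$ complex, is \emph{constrained} if
\begin{equation}\label{con1}
\ip{iU}\psi=\lambda(\eta-\bar\eta),\qquad \int\lambda\psi=0.
\end{equation}
Outside $B_1$ this says that $e^{-i\vt}\psi$ is real.

\begin{lemma}\label{L:iso}
Let $F$ be $L^2(B_1)$ or $C(\bar B_1)$. The map
\[
(k,\eta)\mapsto\Big(\ip{iU}\psi-\lambda(\eta-\bar\eta),\ \int\lambda\psi\Big),\qquad \psi=k\cdot\nabla U-iU\eta,
\]
is an isomorphism from $\R^2\times F$ onto $F\times\C$. Consequently, for constrained $(\eta,\psi)$ and all $k\in\R^2$,
\begin{equation}\label{iso}
|k|+\|\eta\|_{L^2(B_1)}+\|\psi\|_{L^2(B_1)}\le C\|\psi+iU\eta-k\cdot\nabla U\|_{L^2(B_1)}.
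\end{equation}
\end{lemma}

\begin{proof}
The first component is $q^2k\cdot\nabla\vt-(q^2+\lambda)\eta+\lambda\bar\eta$, and $q^2+\lambda>0$. So the map is Fredholm of index $0$. On its kernel,
\[
\eta-\bar\eta=\frac{q^2(k\cdot\nabla\vt-\bar\eta)}{q^2+\lambda}.
\]
Integrating against $\lambda$ gives $\bar\eta=0$. The second component then equals
\[
\frac k2\int\lambda\Big(q'+\frac{\lambda q}{r(q^2+\lambda)}\Big),
\]
so $k=0$ and $\eta=0$. For \eqref{iso}, note that the image of $(k,\eta)$ is bounded by the right-hand side, because of \eqref{con1}.
\end{proof}

The second variation of the energy of $e^{i\eta}(U+\psi)$ on $B_R$ is
\[
\cQ_R(\eta,\psi)=\int_{B_R}|\nabla\psi+iU\nabla\eta|^2+2\ip{\p_jU}{i\psi}\p_j\eta+(q^2-1)|\psi|^2+2\ip U\psi^2 .
\]
For compactly supported pairs, $\cQ_\infty(\eta,\psi)=Q(\psi+iU\eta)$, where
\[
Q(f)=\int_{\R^2}|\nabla f|^2+(q^2-1)|f|^2+2\ip Uf^2 .
\]
We use the following theorem of \cite{dPFK}, which is also recalled in \cite[Section 2]{GPS}. \emph{On the space $\mathcal H$ of functions with $\int|\nabla f|^2+(1-q^2)|f|^2+\ip Uf^2<\infty$, the form $Q$ is nonnegative, and its kernel is spanned by $\p_1U$ and $\p_2U$.}

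\begin{proposition}\label{P:disc}
There is $c>0$ such that, for all large $R$ and all constrained pairs,
\[
\cQ_R(\eta,\psi)\ge c\int_{B_R}|\nabla\eta|^2+|\nabla\psi|^2+|\psi|^2 .
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} We may assume that $\bar\eta=0$. Outside $B_1$ write $\psi=e^{i\vt}\xi$. The integrand there is
\[
|\nabla\xi|^2+q^2|\nabla\eta|^2+4q\xi\,\nabla\vt\cdot\nabla\eta+(3q^2-1+r^{-2})\xi^2,
\]
which is uniformly positive definite for $r\ge R_1$, if $R_1$ is large. With $f=\psi+iU\eta$, the constraint gives $(q^2+\lambda)\eta=\ip{iU}f$. Hence on $B_{R_1}$, the gradients of $\eta$ and $\psi$ are controlled by $|\nabla\psi+iU\nabla\eta|+|\eta|+|\psi|$. So the desired inequality holds up to the error $C\int_{B_{R_1}}\eta^2+|\psi|^2$.

Suppose that the proposition fails along $R\to\infty$. Normalize and pass to a weak limit. By Rellich's theorem and lower semicontinuity, we obtain a nonzero constrained pair with
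\[
\bar\eta=0,\qquad \nabla\eta\in L^2(\R^2),\qquad \psi\in H^1(\R^2),\qquad \cQ_\infty(\eta,\psi)\le0 .
\]

{\bf Step 2.} Compactly supported pairs are dense in the norm $\|\nabla\eta\|_{L^2}+\|\psi\|_{H^1}$, for which $\cQ_\infty$ is continuous. Thus $\cQ_\infty\ge0$, our pair lies in its kernel, and $f$ solves the linearized equation.

The Fourier component of $f$ of the form $ie^{i\vt}a(r)$, with $a$ real, solves that equation by itself. It is regular at $0$, so $a=c_0q$. The rest of $f$ belongs to $\mathcal H$, because the nonradial part of $\eta$, divided by $r$, lies in $L^2$. It solves the linearized equation, so a cutoff argument puts it in the kernel of $Q$. Therefore
\[
\psi+iU(\eta-c_0)-k\cdot\nabla U=0
\]
for some $k$. By \eqref{iso}, $k=0$. The constraints then give $\psi=0$ and $\eta=c_0=\bar\eta=0$, a contradiction.
\end{proof}

\section{energy estimates}

Fix a model. For a small function $h(y)\in\R^2$, let $\Phi_h(y,z)=(y,z+\chi(z)h(y))$, extended by the identity outside the tube. We write the solution of \eqref{model} as
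\begin{equation}\label{dec}
u\circ\Phi_h=e^{i(\Theta_0+\vp)}(w+\zeta)=e^{i(\vp_0+\vp)}(U+\psi),\qquad \psi=e^{i\theta_0}\zeta,
\end{equation}
with $\vp$ real. We impose the rescaled form of \eqref{con1},
\begin{equation}\label{con}
w\im\zeta=\lambda_\e(\vp-\bar\vp),\qquad \int\lambda_\e\psi\,dz=0,
\end{equation}
where $\bar\vp(y)=\int\lambda_\e\vp\,dz/\int\lambda_\e\,dz$. These conditions are linear in $W=(h,\vp,\zeta)$, and they are preserved by every $Z\in\cZ$. Define
\[
\tilde\vp=\vp-\chi\,\omega\cdot h,\qquad D\vp=d\vp-\chi\,\omega\cdot dh,\qquad D\zeta=d\zeta+i\chi\zeta\,d\vt .
\]
Note that $D_a\vp=\p_a\tilde\vp$ and $D_j\vp=\p_j\vp$. The \emph{jet} of $W$ is
\[
\bW=(\sfs,\sff),\qquad \sfs=(\sqrt L\,h,\ dh),\qquad \sff=(\vp,\ D\vp,\ \zeta/\e,\ D\zeta).
\]
The jet of $Z^IW$ is $Z^I\bW$. At each time, put
\begin{gather*}
\|\bW\|^2=\|\sfs\|_{L^2(\Sigma)}^2+\|\sff\|_{L^2(\R^N)}^2,\qquad M_m=\sum_{|I|\le m}\|Z^I\bW\|,\\
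|\sff|_*=\sup_{y'}\|\sff\|_{L^2(B_\rho)}+\e\sup|\sff|,\qquad |\bW|_*=\sup|\sfs|+|\sff|_* .
\end{gather*}
Let $\bar M_m=\sup_tM_m$. Sobolev's inequality gives
\begin{equation}\label{sob}
\sup|Z^I\sfs|+\sup_{y'}\|Z^I\sff\|_{L^2(B_{3r_0})}+\sup_{r\ge2r_0}|Z^I\sff|\le CM_{|I|+N}.
\end{equation}
We will also use the planar inequality $\|f\|_{L^s}\le C\sqrt s\,\|f\|_{H^1}$ with $s=L$. It implies that the mean of $f$ on a disc of radius at least $\e^2$ is at most $C\sqrt L\,\|f\|_{H^1}$.

\begin{proposition}\label{P:main}
For small $\e$, problem \eqref{model} has a smooth solution on $[t_0,t_1]$. It has the form \eqref{dec}, \eqref{con}, with $h,\vp,\psi$ smooth and $W=0$ near $t_0$. For every $m\ge1$,
\begin{gather}
\bar M_m\le C_mL^{-1/2},\label{m1}\\
\bar M_m^2\le C_m\big(\e^2L+\|K\|_{C^{m+1}}\|h\|_{C^m}\big),\label{m2}\\
\|K\|_{C^m}\le C_m\sqrt L\,\bar M_{m+N}.\label{m3}
\end{gather}
Moreover, for $r\le2r_0$ and all $l$ and $I$,
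\begin{equation}\label{m4}
|(\e\nabla)^lZ^I\psi|+\e|\nabla Z^I\vp|\le C_{l,I}\,\bar M_{|I|+N}^{1/2}.
\end{equation}
\end{proposition}

\subsection{the action in the new variables}

Let $p=e^{-i(\Theta_0+\vp)}(du)\circ\Phi_h$, where $du$ is computed before composing with $\Phi_h$. The form $\beta=d\Theta_0-\chi\,d\vt$ is bounded together with its $Z$-derivatives. The chain rule gives
\begin{equation}\label{p}
\begin{gathered}
\tilde p:=p^0+D\zeta+i(w+\zeta)D\vp+i\zeta\beta,\\
p_z=(1+\nabla\chi\otimes h)^{-1}\tilde p_z,\qquad
p_a=\tilde p_a+\chi\,\p_ah\cdot\big(i(w+\zeta)\omega-p_z\big),
\end{gathered}
\end{equation}
and $p=\tilde p$ for $r\ge\rho$. Put $J=1+h\cdot\nabla\chi$ and $\varrho=\e^{-1}(|w+\zeta|^2-1)$. The action whose first variation is $\cN(u)$ equals $\iint\cL(\bW)$, where
\[
\cL(\bW)=J\Big(\tfrac12(G^{\alpha\beta}\circ\Phi_h)\ip{p_\alpha}{p_\beta}+\tfrac14(\mu\circ\Phi_h)\varrho^2\Big).
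\]

Let $X=(k,\eta,\xi)$ be a variation of $W$, not necessarily satisfying \eqref{con}. Denote its jet by $\bX$, and put $\tilde\eta=\eta-\chi\omega\cdot k$. It induces the variation $e^{i(\Theta_0+\vp)}\dot v$ of $u$ at the point $\Phi_h(y,z)$, where
\[
\dot v=\xi+i(w+\zeta)\eta-\chi k\cdot p_z=\xi+i(w+\zeta)\tilde\eta+\chi k\cdot\big(i(w+\zeta)\omega-p_z\big).
\]
Set $\cS(\bW)[X]=J\ip{(V\circ\Phi_h)(w+\zeta)}{\dot v}$, and
\[
\tilde\cL=\cL-\cL(0)-\cL'(0)\bW,\qquad \tilde\cS=\cS-\cS(0).
\]
Then \eqref{model} implies, for $X$ with compact support in time,
\begin{equation}\label{weak}
\iint\tilde\cL'(\bW)[\bX]=\iint\tilde\cS(\bW)[X]-\int\cR[X]\,dt,
\end{equation}
where
\[
\cR[X]=\int_{\R^N}\ip\cE{\xi+iw\eta}-\int_\Sigma K\cdot k .
\]
By \eqref{res}, the $L^2$ norm of $Z^I\cE$ is at most $C\sqrt L$. On each normal disc, the norm of $Z^I\im\cE$ in the dual of $L^s$, $s=L$, is at most $C\e$. Hence
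\begin{equation}\label{R}
|(Z^I\cR)[X]|\le C\e\sqrt L\,\|\bX\|+C\|K\|_{C^{|I|}}\|k\|_{L^2(\Sigma)}.
\end{equation}

To describe $\tilde\cL$ we need some terminology.
\begin{itemize}
\item A \emph{fixed field} is a function $a$, independent of $W$, with $|Z^Ia|_*\le C_I$ for all $I$.
\item A \emph{multiplier} is a function $c(t,x,\sfs)$ that is independent of $\sfs$ for $r\ge\rho$, and whose derivatives in $\cZ$ and $\sfs$ are all uniformly bounded for $|\sfs|\le1$.
\item An \emph{admissible field} is a finite sum of terms $c\,\e^{n-1}a_1\cdots a_n$, $n\ge1$. Here $c$ is a multiplier, and each $a_i$ is a fixed field or a real component of $\sff$.
\item An \emph{admissible density} is a finite sum of products of two admissible fields.
\end{itemize}
Admissibility is preserved by Lie differentiation at fixed $\bW$, and by multiplication by $\zeta=\e(\zeta/\e)$. If $\cA$ is an admissible density, $n\ge2$ and $|\bW|_*\le1$, then
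\begin{equation}\label{multi}
\Big|\int_{\R^N}\cA^{(n)}(\bW)[\bX_1,\dots,\bX_n]\Big|\le C\|\bX_1\|\,\|\bX_2\|\prod_{i\ge3}|\bX_i|_* .
\end{equation}
To see this, consider one term in the region $r<\rho$. Estimate two of the factors $a_i$ in $L^2(B_\rho)$, including any that are occupied by $\bX_1$ or $\bX_2$. Estimate the other factors, each with its power of $\e$, in $L^\infty$. Then use the Cauchy-Schwarz inequality on $\Sigma$. For $r\ge\rho$, both $\bX_1$ and $\bX_2$ occupy factors $a_i$, and the estimate is immediate.

\begin{lemma}\label{L:adm}
The fields $\hat p:=p-p^0$ and $\varrho$ are admissible. So is the density $\tilde\cL$. So is $\cS(\bW)[X]$, if $k$ is counted among the variables $\sfs$, and $\tilde\eta,\xi$ among the variables $\sff$.
\end{lemma}

\begin{proof}
The following are fixed fields:
\[
w,\quad \e^{-1}(w^2-1),\quad p_a^0,\quad L^{-1/2}p^0_z,\quad zp^0_z,\quad iw\omega-p^0_z=-\nabla w-iw\lambda_\e\nabla\vt-iw\nabla\vp_0,
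\]
where the last four are considered for $r<\rho$. Also, $w$, $\beta$, $\e\omega$ and $\e p^0$ are multipliers, and $p^0$ is a fixed field on $\{r>\rho/2\}$. By \eqref{p}, the fields $\hat p$, $\varrho$ and $\dot v$ are admissible. This settles $\cS$, and also $\cL$ for $r>\rho/2$.

For $r<\rho/2$ we have $J=1$, and the coefficients are evaluated at $(y,z+h)$. Only the terms containing $p^0_z$ need attention. The field $hp^0_z=(\sqrt Lh)(L^{-1/2}p^0_z)$ is admissible. Since $G^{aj}(y,0)=0$, the field $G^{aj}(y,z+h)p^0_j$ is admissible as well.

The remaining term is $G^{jl}(y,z+h)\ip{p^0_j}{\frac12p^0_l+\hat p_l}$. We expand the coefficient in $h$. Apart from terms that are constant or linear in $\bW$, this produces multipliers times
\[
(hp_z^0)(hp_z^0),\qquad (hp^0_z)\,\hat p_z,\qquad (\e p^0_z)(\zeta/\e)\nabla\vp,
\]
all of which are admissible. Subtracting the affine Taylor polynomial of an admissible density leaves it admissible.
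\end{proof}

\subsection{coercivity}

Let $\cB_0$ be the quadratic form $\int_{\R^N}\tilde\cL''(0)$. For $Y=(k,\eta,\xi)$, split the jet as $\bY=\bY^0+\bY'$. Here $\bY^0$ consists of the time components $\p_tk$, $D_0\eta$, $D_0\xi$, and $\bY'$ of all the others.

\begin{lemma}\label{L:coer}
If $\rho$ is fixed small enough, $\e$ is small, and $Y$ satisfies \eqref{con} at all times, then
\[
\cB_0[\bY']-\cB_0[\bY^0]\ge c\|\bY\|^2-C\|\tilde\eta\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
In Steps 1 and 2, constants are independent of $\rho$ unless marked, and $o(1)$ refers to $\e\to0$ with $\rho$ fixed.

{\bf Step 1.} By \eqref{multi}, the terms that contain the entry $\sqrt Lk$ contribute at most $C_\rho\sqrt L\|k\|_{L^2}\|\bY\|$. To compute the others we set $h=0$ in \eqref{p}, but keep $dh$. The linear part of $p$ is then
\[
P=D\xi+iwD\eta-\chi\,dk\cdot(\nabla w+iw\lambda_\e\nabla\vt),
\]
plus the term $i\xi\beta-iw\chi\,dk\cdot\nabla\vp_0$. The latter has $L^2$ norm at most $(C\rho+o(1))\|\bY\|$, while $\|P\|_{L^2}\le C\|\bY\|$.

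The quadratic part of $p$ is $i\xi D\eta+\chi\,dk\cdot(i\xi\omega-P_z-i\xi\beta_z)$. In $\cB_0$ it is paired with $G^{\alpha\beta}p^0_\alpha$. By (M2), the tangential components of $G^{\alpha\beta}p^0_\alpha$ are bounded. So the terms with $dk$ contribute at most $(C\rho+o(1))\|\bY\|^2$. The normal components are $\mu_0e^{-i\vt}\p_jU$ up to a bounded error, and they are $O(\e^{-1/2})$ for $r>\sqrt\e$. Put $\psi=e^{i\theta_0}\xi$. Up to the errors just listed, $\cB_0[\bY']-\cB_0[\bY^0]$ equals
\begin{multline}\label{B0}
\int-G^{00}|P_0|^2+\sum_{\alpha,\beta\ne0}G^{\alpha\beta}\ip{P_\alpha}{P_\beta}+\frac\mu{\e^2}\big((w^2-1)|\xi|^2+2w^2(\re\xi)^2\big)\\
+\int_{r<\sqrt\e}2\mu_0\ip{\p_jU}{i\psi}\p_j\eta .
\end{multline}

{\bf Step 2.} On $\{r>\sqrt\e\}$, the function $\xi$ is real, $w=1+O(\e)$, and $P=d\xi+iD\eta$ up to $o(1)\|\bY\|$ in $L^2$. So this region controls $D\xi$, $D\eta$ and $\xi/\e$ there.

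On $\{r<\sqrt\e\}$ we may replace $G^{aj},G^{jl},\mu$ by $0,\mu_0\delta^{jl},\mu_0$, at a cost of $o(1)\|\bY\|^2$. On each normal disc, \eqref{B0} is then at least
\[
\mu_0\,\cQ_{\e^{-1/2}}\big(\eta(\e\,\cdot),\psi(\e\,\cdot)\big)+c\sum_a\int|P_a|^2dz .
\]
By Proposition \ref{P:disc}, the first term controls $\nabla\eta$, $\nabla\psi$ and $\psi/\e$. On $B_\e$,
\[
e^{i\vt}P_a=\p_a\psi+iU\p_a\eta-\p_ak\cdot\nabla U,
\]
and $\p_aY$ satisfies \eqref{con}. After rescaling, \eqref{iso} shows that $\|P_a\|_{L^2(B_\e)}$ controls $|\p_ak|$ and the $L^2(B_\e)$ norms of $\p_a\eta$ and $\p_a\psi$. It therefore controls those of $D_a\eta$ and $D_a\xi$. For $\e<r<\sqrt\e$,
\[
\re P_a=\p_a\xi-\p_ak\cdot\nabla w,\qquad \im P_a=wD_a\eta,
\]
and $\|\nabla w\|_{L^2(B_\rho)}\le C$. Thus $P_a$ controls $D_a\xi$ and $D_a\eta$ here as well.

We have now controlled every entry of $\bY$ except $\sqrt Lk$ and $\eta$, with a constant independent of $\rho$. Fixing $\rho$ small, we obtain
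\[
\cB_0[\bY']-\cB_0[\bY^0]\ge c\|\bY\|^2-C\big(L\|k\|_{L^2}^2+\|\eta\|_{L^2}^2\big).
\]

{\bf Step 3.} On $B_\rho$ we have $\|\chi\omega\cdot k\|_{L^2}\ge c\sqrt L|k|$ and $\|\chi\omega\cdot k\|_{L^1}\le C|k|$. By Rellich's theorem, for every $\delta>0$,
\begin{align*}
\sqrt L|k|+\|\eta\|_{L^2}&\le C\|\tilde\eta\|_{L^2}+C\|\eta\|_{L^2}\le C\|\tilde\eta\|_{L^2}+\delta\|\nabla\eta\|_{L^2}+C_\delta\|\eta\|_{L^1}\\
&\le\delta\|\nabla\eta\|_{L^2}+C_\delta\big(\|\tilde\eta\|_{L^2}+|k|\big).
\end{align*}
The last term is absorbed when $L$ is large. Outside $B_\rho$, $\eta=\tilde\eta$. Square, integrate over $\Sigma$, and take $\delta$ small.
\end{proof}

\subsection{pointwise estimates}

Below, $\delta_0$ is a small fixed constant.

\begin{lemma}\label{L:pt}
Suppose that \eqref{dec} and \eqref{con} hold on a time interval on which $|\bW|_*\le\delta_0$ and $M_m\le\Lambda L^{-1/2}$. Then \eqref{m4} holds there for $|I|+4l+m_0\le m$. Here $m_0$ depends only on $N$, and the constant depends on $\Lambda$. In particular, if $m$ is large,
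\begin{equation}\label{low}
\sum_{|I|\le m/2+1}|Z^I\bW|_*\le C(\Lambda)L^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We work on normal discs of radius comparable to $\e$, centered in $\{r\le2r_0\}$, and rescaled to unit size. By \eqref{sob}, the mean of $Z^I\vp$ on such a disc is at most $C\sqrt L\cdot\Lambda L^{-1/2}$. So $Z^I\vp$ and $Z^I\psi$ are bounded in $H^1$ of the rescaled disc for $|I|\le m-N$. Hence, for $v=u\circ\Phi_h$, the functions $Z^Iv$ are bounded in $W^{1,3/2}$.

The function $v$ solves \eqref{model} with coefficients that depend smoothly on $h$ and $dh$. Their normal block $G_h^{jl}$ is uniformly elliptic. For $r<3r_0$ the derivatives $\p_a$ are in the span of $\cZ$. Applying $Z^I$, we find that $\e^2G_h^{jl}\p_j\p_lZ^Iv$ is a sum, with smooth bounded coefficients, of terms
\begin{gather*}
Z^{I'}\big((|v|^2-1)v\big)\quad(|I'|\le|I|),\qquad (\e\nabla)^2Z^{I'}v\quad(|I'|<|I|),\\
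\e^2\nabla Z^{I'}v\quad\text{and}\quad\e^2Z^{I'}v\quad(|I'|\le|I|+2).
\end{gather*}
Recall that $W^{1,3/2}\subset L^6$, and that $W^{n,3/2}$ is an algebra for $n\ge2$. Interior elliptic estimates and induction on $|I|$ therefore gain one normal derivative at the cost of two fields $Z$. This bounds $(\e\nabla)^nZ^Iv$ uniformly for $|I|+2n+C\le m$, with $C=C(N)$.

The first condition in \eqref{con} reads
\begin{equation}\label{ptw}
\ip{iU}{e^{-i(\vp_0+\vp)}v}-\lambda_\e(\vp-\bar\vp)=0.
\end{equation}
For fixed $\bar\vp$, the derivative of the left-hand side in $\vp$ is $-(w^2+\ip U\psi+\lambda_\e)\le-c$. Also, $\vp$ and $Z^I\bar\vp$ are bounded. Implicit differentiation transfers the bounds from $v$ to $\vp$, and then to $\psi$.

On the rescaled discs, $Z^I\psi$ and $\e\nabla Z^I\vp$ have $L^2$ norm at most $CM_{|I|+N}$. The planar interpolation inequality $\|f\|_{C^l}^2\le C\|f\|_{L^2}\|f\|_{C^{2l+1}}$ now gives \eqref{m4}. Together with \eqref{sob} and the bounds on $Z^I\vp$ and $Z^I\psi$, this gives \eqref{low}.
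\end{proof}

\subsection{proof of Proposition \ref{P:main}}

{\bf Step 1.} Near $t_0$ we have $u=U$ and $W=0$. The solution stays smooth as long as it is bounded, and it equals $1$ outside a fixed ball.

The decomposition can be continued past any time at which $|\bW|_*\le\delta_0$. Indeed, for each $y$, regard \eqref{con} as an equation for $(h/\e,\vp)\in\R^2\times C(\bar B_\e)$, with $\psi$ defined by \eqref{dec}. After rescaling, its linearization is within $C(\delta_0+\e)$ of the isomorphism in Lemma \ref{L:iso}. So the implicit function theorem applies. For $r\ge\e$, $\vp$ is the continuous argument of $e^{-i\Theta_0}u\circ\Phi_h$. Smoothness in $z$ follows from \eqref{ptw}.

Fix a large $m$, and consider an interval $[t_0,t_*]$ on which the hypotheses of Lemma \ref{L:pt} hold. For $\e<\e(\Lambda,m)$, the left-hand side of \eqref{low} is as small as we please. The constants in Steps 2 and 3 then do not depend on $\Lambda$.

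{\bf Step 2.} Let $|I|=m$ and $Y=Z^IW$, and let $\cB=\int_{\R^N}\tilde\cL''(\bW)$. In \eqref{weak}, replace $X$ repeatedly by $ZX$ and integrate by parts. This gives
\begin{equation}\label{diff}
\int\big(\cB[\bY,\bX]+R_I[\bX]\big)\,dt=\int F_I[X]\,dt,\qquad F_I=\int_{\R^N}Z^I\big(\tilde\cS(\bW)\big)-Z^I\cR .
\end{equation}
By the Leibniz rule and $\tilde\cL'(0)=0$, the form $R_I$ is a sum of terms
\[
\int_{\R^N}\cA^{(n+1)}(s\bW)[Z^{I_1}\bW,\dots,Z^{I_n}\bW,\ \cdot\ ],
\]
possibly averaged over $s\in[0,1]$. Here $\cA$ is admissible, $n\ge1$, $|I_i|<m$ and $\sum|I_i|\le m$. Even after one more time derivative, at most one factor has order above $m/2+1$. So \eqref{multi} and \eqref{low} give, in the dual norms to $\|\cdot\|$,
\begin{equation}\label{bds}
\|R_I\|\le CM_{m-1},\quad \|\p_tR_I\|\le CM_m,\quad \|\p_t\cB\|\le C,\quad \|\cB-\cB_0\|\le C|\bW|_* .
\end{equation}

Take $X=\vt_1(t)\,\p_tY$ in \eqref{diff}, with $\vt_1$ an arbitrary test function of $t$. The jet of $X$ is $\vt_1\p_t\bY+\vt_1'\bY^0$. Hence
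\[
\frac d{dt}\big(\cB[\bY,\bY^0]+R_I[\bY^0]\big)=\cB[\bY,\p_t\bY]+R_I[\p_t\bY]-F_I[\p_tY].
\]
It follows that the energy
\[
E_I=\tfrac12\cB[\bY',\bY']-\tfrac12\cB[\bY^0,\bY^0]+R_I[\bY']
\]
satisfies
\begin{equation}\label{dE}
E_I'=\tfrac12(\p_t\cB)[\bY,\bY]+(\p_tR_I)[\bY]+F_I[\p_tY].
\end{equation}

{\bf Step 3.} The form $\tilde\cS$ involves $X$ only through $(k,\tilde\eta,\xi)$. For $X=\p_tY$, these are the entries of $\bY^0$. By Lemma \ref{L:adm} and \eqref{multi}, its contribution to \eqref{dE} is at most $CM_m^2$. In the term $(Z^I\cR)[\p_tY]$ we integrate by parts in time and use \eqref{R}. Write $\bar M_m(t)$ for the supremum over $[t_0,t]$, and put
\[
A=\|K\|_{C^{m+1}}\ \sup_{[t_0,t_*]}\sum_{|I'|\le m}\|Z^{I'}h\|_{L^2(\Sigma)} .
\]
Then
\[
E_I(t)\le C\int_{t_0}^tM_m^2+C\e\sqrt L\,\bar M_m(t)+CA .
\]
On the other hand, $Y$ satisfies \eqref{con}. So Lemma \ref{L:coer} and \eqref{bds} give
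\[
E_I\ge c\|\bY\|^2-C\|Z^I\tilde\vp\|_{L^2}^2-CM_{m-1}^2 .
\]
Since $\p_t\in\cZ$ and $\p_t\tilde\vp=D_0\vp$, both $M_{m-1}(t)$ and $\|Z^I\tilde\vp(t)\|_{L^2}$ are at most $C\int_{t_0}^tM_m$. Summing over $I$ and applying Gr\"onwall's inequality, we get
\begin{equation}\label{gron}
\bar M_m(t_*)^2\le C(\e^2L+A).
\end{equation}

Now $K=O(1)$, so $A\le CL^{-1/2}\bar M_m(t_*)$. Thus $\bar M_m(t_*)\le C_1L^{-1/2}$, with $C_1$ independent of $\Lambda$. Take $\Lambda=2C_1$. In view of \eqref{low}, both hypotheses of Lemma \ref{L:pt} are strictly improved. By Step 1 they persist up to $t_1$.

The decomposition does not depend on $m$, so \eqref{m1} and \eqref{m4} hold at all orders. Steps 2 and 3 then apply to every $m\ge1$, and \eqref{gron} gives \eqref{m2}.

{\bf Step 4.} Take $X=(k,0,0)$ in \eqref{weak}. Its jet is linear in $(k,dk)$, with norm at most $C\sqrt L(\|k\|_{L^2}+\|dk\|_{L^2})$. Therefore $K=\Pi-\p_a\Pi^a$, where the estimates of Step 2 give
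\[
\|Z^I\Pi\|_{L^2(\Sigma)}+\|Z^I\Pi^a\|_{L^2(\Sigma)}\le C\sqrt L\,M_{|I|}.
\]
Sobolev's inequality on $\Sigma$ yields \eqref{m3}. \qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Let $u_\e$ be the solution of the model in Lemma \ref{L:model}. It solves \eqref{gl} near $\bar\Omega$. By \eqref{m1} and \eqref{sob}, $\|h\|_{C^m}\le C_m/L$ for all $m$.

\smallskip
{\bf Step 1: proof of \eqref{c1}.} After composing with $\Phi_h$, the tensor $\cT_\e(u_\e)$ is a quadratic form in $(p,\varrho)$. By Lemma \ref{L:adm} and \eqref{m1},
\[
\|\hat p\|_{L^2}\le CL^{-1/2},\qquad \|\varrho\|_{L^2}\le C.
\]
Also, $p^0$ differs from $1_{r<\rho/2}\,e^{-i\vt}dU$ by a bounded form with bounded support. On $B_{\rho/2}$ we have $\|\nabla U\|_{L^1}\le C$ and $\|\nabla U\|_{L^2}\le C\sqrt L$. So, up to an error bounded in $L^1$, we may replace $(p,\varrho)$ by $(1_{r<\rho/2}\,e^{-i\vt}dU,\,0)$. Next,
\begin{equation}\label{mom}
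\int_{B_{\rho/2}}(r+|h|)|\nabla U|^2dz\le C,\qquad \int_{B_{\rho/2}}\ip{\p_jU}{\p_lU}\,dz=\pi L\,\delta_{jl}+O(1).
\end{equation}
The first estimate gives the weighted bound in \eqref{c1}. It also allows us to evaluate the metric and any Lipschitz test tensor at $(y,0)$ instead of $(y,z+h)$, with a bounded error. By the second estimate, the integral over each normal disc is then $\pi L$ times the identity minus the normal projection, up to $O(1)$. This is $\pi L$ times the tangential projection, which proves the upper bound. The lower bound follows from Remark \ref{R:opt}, since $u_\e$ has degree one on the circles considered there.

\smallskip
{\bf Step 2: the zero set.} By \eqref{m4} and \eqref{sob}, $U+\psi$ has no zeros for $r\ge\e$. On the rescaled core it is $C^1$-close to the diffeomorphism $U_1$. So it has exactly one zero $\e z_0(y)$ on each normal disc. Implicit differentiation and \eqref{m4} give
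\begin{equation}\label{z0}
|z_0|\le C\sup|\psi|,\qquad \|z_0\|_{C^m}\le C_m\bar M_{m+N}^{1/2}.
\end{equation}
The zero set of $u_\e$ is thus the graph $\Gamma_\e$ of $h_\e=h+\e z_0$. This proves \eqref{c2}, and $\Gamma_\e$ is timelike for small $\e$.

\smallskip
{\bf Step 3: recentering.} Let $f(y)$ be small in $C^\infty$ and vanish near $t_0$. Project the vectors $\p_{z^j}$ onto the $g$-normal space of the graph of $f$, and orthonormalize them. Let $\Xi_f$ be the resulting normal exponential map for $r<4r_0$, interpolated with the identity for $r>5r_0$. It depends smoothly on $f$, it is the identity near $t_0$, and $\Xi_0$ is the identity. Pull back $g$ and the densities $\mu,V$ by $\Xi_f$, and let $H[f]$ be the coefficient in (M2).

The map $f\mapsto H[f]$ is the $g$-mean curvature operator of graphs, plus a lower-order term that vanishes for $t\ge-T_1$. We have $H[0]=0$, and the linearization is a system of wave equations that extends $\cJ$. We denote it by $\cJ$ as well. By \eqref{c2}, $H[h_\e]=O(1/L)$ in every $C^m$. So the pullback by $\Xi_{h_\e}$ is again a model, on $[-T_2,T_1]$, and its solution is $u_\e\circ\Xi_{h_\e}$.

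Apply Proposition \ref{P:main} to this model. From now on $W$, $M_m$, $K$, $\vp_*$ and $z_0$ refer to it. The zero set is now exactly $\{z=0\}$, so $h=-\e z_0$. By \eqref{z0},
\[
\|h\|_{C^m}\le C_m\,\e\,\bar M_{m+N}^{1/2}.
\]
Since $K=O(1)$, \eqref{m2} gives $\bar M_m\le C_m\e^{1/2}$ for every $m$. Using \eqref{m3} as well,
\[
\bar M_m^2\le C_m\big(\e^2L+\e\sqrt L\,\bar M_{m+N+1}^{3/2}\big).
\]
One application of this inequality gives $\bar M_m\le C_m\e^{3/4}$ for every $m$. A second gives
\begin{equation}\label{fine}
\bar M_m\le C_m\,\e\sqrt L\qquad\text{for every }m.
\end{equation}

\smallskip
{\bf Step 4: proof of \eqref{c3} and \eqref{law}.} Let $\Theta_\e=\theta_0+\vp_*$, viewed in the original variables. By Lemma \ref{L:phase}, it is a vortex phase for $\Gamma_\e$ in $\Omega$. By \eqref{m3} and \eqref{fine}, $\|K\|_{C^m}\le C_m\e L$. Together with \eqref{force}, this is \eqref{law}.

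By \eqref{sob} and \eqref{fine}, the means of $\vp$ and $\psi$ on normal discs of radius $\e^2$ are $O(\e L)$. By \eqref{m4}, their oscillations on these discs are $O(\e)$. For $r\ge2r_0$ we use \eqref{sob} directly. Hence $|\vp|+|\psi|\le C\e L$ everywhere, and $|h|\le C\e^2L$ by \eqref{z0}. Since $|\nabla u_0|\le C/\e$, it follows that
\[
|u_\e\circ\Xi_{h_\e}-u_0|\le C\e L .
\]
Finally, $w|\vp_0-\vp_*|\le C\e$ and $|w-q(d_\e/\e)|\le C\e^2$. This proves \eqref{c3}.

\smallskip
{\bf Step 5: proof of \eqref{series}.} Let $\bb[f]$ be the regular part produced by the proof of Lemma \ref{L:phase} for the coefficients pulled back by $\Xi_f$. It does not depend on $\e$. Differentiate the linear problem \eqref{phi1} with respect to $f$. The result is a problem of the same type, whose source lies in $L^s$ of each normal disc for all $s<\infty$, together with its $Z$-derivatives. So $\bb[f]$, and the phase away from the surface, have Taylor expansions in $f$ of every order, in every $C^m$, with a finite loss of derivatives. In particular $\Theta_\e$ converges to the phase $\Theta$ of the first model, and $\bb=\bb[0]$.

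Step 4 shows that, on the whole interval $[-T_2,T_1]$ and in every $C^m$,
\[
\cJ h_\e=\big(\cJ h_\e-H[h_\e]\big)+\frac2{L+\kappa}\,\bb[h_\e]+O(\e).
\]
The first term on the right vanishes to second order in $h_\e$. Suppose that $h_\e$ has an expansion in powers of $1/L$ with remainder $O(L^{-l})$; for $l=1$ this is \eqref{c2}. Then the right-hand side has an expansion with remainder $O(L^{-l-1})$. Since $h_\e$ vanishes near $t_0$, the energy estimates for $\cJ$ give such an expansion for $h_\e$. This proves \eqref{series} by induction, and the leading terms give $\cJ h_1=2\bb$.

Including $\phi$ in \eqref{V} adds $(1-\sigma)\phi$ to $\Theta$. This proves the last assertion of Theorem \ref{T2}. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{L:phase}]
Let $\vp_s=\frac12\chi_0\,(H\cdot z^\perp)\ln r$, so that $\Delta\vp_s=H\cdot\nabla\vt$ for $r<3r_0$. By (M2),
\[
\p_\alpha(G^{\alpha\beta}\p_\beta\vt)=-\mu_0H\cdot\nabla\vt+O(1).
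\]
So the singular terms cancel in
\[
f_1:=\im V+\p_\alpha\big(G^{\alpha\beta}\p_\beta(\theta_0+\vp_s)\big),
\]
and $r^l\nabla^lf_1=O(\ell)$. By (M1) and (M3), $f_1$ vanishes near $t_0$ and outside a ball. Set $\vp_*=\vp_s+\vp_1$, where $\vp_1$ is the solution with zero data of
\begin{equation}\label{phi1}
-\p_\alpha(G^{\alpha\beta}\p_\beta\vp_1)=f_1 .
\end{equation}

Apply $Z^I$ to \eqref{phi1}. The commutators are divergences of first derivatives of $Z^{I'}\vp_1$, with $|I'|<|I|$. In the energy estimate they are handled by integrating by parts in space and in time, as $R_I$ was in \eqref{dE}. Thus $Z^I\vp_1$ is bounded in $H^1(\R^N)$, for every $I$. By Sobolev's inequality, $\vp_1=O(1)$ for $r\ge2r_0$, and $Z^I\vp_1$ is bounded in $H^1$ of each normal disc.

On these discs \eqref{phi1} is elliptic. The terms with $y$-derivatives can be put on the right-hand side, as in Lemma \ref{L:pt}. This bounds $Z^I\vp_1$ in $W^{2,2}$, and then in $W^{2,s}$ for all $s<\infty$. So $\nabla Z^I\vp_1$ is bounded and continuous, and we define $\bb$ by
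\[
\bb\cdot z^\perp=\nabla\vp_1(y,0)\cdot z .
\]
Interior estimates for $\vp_1-\vp_1(y,0)$ on dyadic annuli give $r^l\nabla^{l+1}\vp_1=O(1)$. Returning to \eqref{phi1} and using (M2), we get $\Delta\vp_1=O(\ell)$. The Newtonian potential then gives $\nabla\vp_1-\nabla\vp_1(y,0)=O(r|\ln r|\,\ell)$. This proves \eqref{exp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:res}]
Put $\vp_c=\vp_0-\vp_*$, which is supported in $\{r\le\e\}$. By the equation for $\vp_*$,
\begin{align*}
\re\cE&=-\p_\alpha(G^{\alpha\beta}\p_\beta w)+wG^{\alpha\beta}\p_\alpha\Theta_0\p_\beta\Theta_0+\mu\e^{-2}(w^2-1)w-w\re V,\\
\im\cE&=-2G^{\alpha\beta}\p_\alpha w\,\p_\beta\Theta_0-w\,\p_\alpha(G^{\alpha\beta}\p_\beta\vp_c).
\end{align*}
For $r\ge r_0$ these are $O(1)$ and $O(\e^2)$. For $r<r_0$ we use (M2), the equation for $q$, and the bounds $w\le Cr/\e$ and $|\nabla w|\le C\e^2(r+\e)^{-3}$. They give
\begin{align*}
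\re\cE&=\mu_0\big(H\cdot\nabla w+2w\nabla\vt\cdot\nabla\vp_0\big)+O(1),\\
\im\cE&=-\mu_0\big(2\nabla w\cdot\nabla\vp_0+w\Delta\vp_c\big)+O\big(\e^2(r+\e)^{-2}\big).
\end{align*}
By \eqref{exp}, $w\Delta\vp_c=O(1/\e)$. This proves \eqref{res}.

Next,
\[
K=\int\chi\big(\re\cE\,\nabla w+\im\cE\,w\nabla\Theta_0\big)\,dz .
\]
The two remainders above contribute $O(\e)$, and so does replacing $\nabla\Theta_0$ by $\nabla\vt$. Write $\vp_0=\vp_*+\vp_c$. The contribution of $\vp_c$ to $K_j/\mu_0$ is
\[
\int\p_j(w^2)\,\nabla\vt\cdot\nabla\vp_c-\operatorname{div}(w^2\nabla\vp_c)\,\p_j\vt=\int\nabla\vp_c\cdot\p_j(w^2\nabla\vt)=0,
\]
because $w^2\nabla\vt$ is smooth and divergence free.

Let $B=\frac12H\ln r+\bb$. By \eqref{exp}, $\nabla\vp_*=\nabla(B\cdot z^\perp)+O(L(r+\e))$, and the error contributes $O(\e L)$ to $K$. With $e_r=z/r$ and $e_\vt=z^\perp/r$, the remaining integrand is $\mu_0\chi$ times
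\[
w'^2(H\cdot e_r)e_r-\frac{(w^2)'}r\Big((B\cdot e_r)e_r+\big((B+\tfrac12H)\cdot e_\vt\big)e_\vt\Big).
\]
Up to $O(\e^2)$ we may integrate over the whole plane, with $w=q(r/\e)$. Since
\[
\int_0^\infty(w^2)'\ln r\,dr=-L+\int_0^\infty(q^2)'\ln r\,dr,
\]
the integral equals
\[
\pi\int_0^\infty\Big(rw'^2H-(w^2)'\big(H\ln r+2\bb+\tfrac12H\big)\Big)dr=\pi\big((L+\kappa)H-2\bb\big).
\]
This proves \eqref{force}.
\end{proof}

\end{document}
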